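\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}

\newcommand{\an}{\mathord{\triangleright}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{\bf Finite Complete Rewriting Systems for All One-Relator Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
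We study solutions of the word problem by a finite list of replacements of factors, where the replacements may be made in any order and must always end at the same word. Such a list is called a finite complete rewriting system.

We prove that every finitely generated one-relator group has one, which answers a long-standing question. The proof follows the Magnus hierarchy. Along the way we rewrite paths in a finite graph instead of words, which lets us use several normal forms for one group at the same time. A last step removes the graph.
\end{abstract}

\section{Introduction}

In 1932, Magnus solved the word problem for groups with one defining relator \cite{Ma}. His algorithm recurses through a tower of auxiliary groups. A much simpler kind of solution is a \emph{finite complete rewriting system} \cite{BO}. This is a finite list of replacements $u\to v$, over some finite generating alphabet, which may be applied in any order, always come to a stop, and leave a word depending only on the group element.

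In 1987, Squier showed that a solvable word problem does not guarantee such a system \cite{Sq}. In fact, a group which has one must be of type $FP_\infty$ \cite{An}. One-relator groups pass this test, by Lyndon's identity theorem. Whether they all have finite complete rewriting systems is a long-standing open problem, as is the same question for one-relator monoids. See \cite{GSt} and \cite{LN} for background. We settle the problem for groups.

\begin{thm}\label{main}
Every finitely generated one-relator group has a finite complete rewriting system.
\end{thm}

Systems were known for various families, including surface groups \cite{LC,He} and, since the property is closed under extensions \cite{GS}, cyclic extensions of finitely generated free groups. The closest earlier work is that of Gray and Linton \cite{GL}. They treat graphs of free groups and give applications to free-by-cyclic, one-relator and three-manifold groups. Like us, they rewrite relative to subgroups and make use of extra free factors. Theorem \ref{main} needs no hypothesis on the relator. It applies, for instance, to $\gen{a,t\mid (t^{-1}at)^{-1}a(t^{-1}at)=a^2}$, whose Dehn function outgrows every fixed tower of exponentials \cite{Ge}.

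The terms \emph{hit}, \emph{down jump} and \emph{avoider} come from Kuszmaul's study of pattern-replacements in permutations \cite[Section 4]{Ku}. There, a class is represented by the one member to which no down jump applies. Representatives are found by a generalized stooge sort, which uses the inductive hypothesis to normalize overlapping stretches of a permutation again and again. We treat an HNN extension in a similar way. Its stretches are the syllables, and neighboring syllables overlap in an edge group. In \cite{Ku}, lexicographic order makes the process halt. Our words grow, so we show instead that the traffic across each overlap eventually runs in only one direction.

Several other ingredients are classical. They are Newman's lemma \cite{Ne}, prefix rewriting for cosets \cite{KM}, pushing edge groups through a graph of groups \cite{HS}, and the universal group of a groupoid \cite{Hi}. We use the hierarchy of Magnus and Moldavanski\u{\i} \cite{LS} in the covering-space form of Masters \cite{Ms} and Linton \cite{Li}. The main new steps are Theorems \ref{mixed} and \ref{remove}.

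We first rewrite relative to Magnus subgroups, allowing our words to be paths in a graph (Section \ref{secmagnus}). We then deduce Theorem \ref{main} (Section \ref{secmain}). Both sections cite general results on HNN extensions, which are proved independently in Section \ref{secgen}. Section \ref{secend} lists some open problems. The remainder of this section fixes our vocabulary.

\begin{defn}
Consider a finite directed graph in which each edge has a \emph{value} in a group $G$. Its vertices are \emph{sites}, its edges are \emph{letters}, and its directed paths are \emph{words}. Each site has an empty word. A word which begins and ends at the same site is a \emph{loop}. The value $\bar w$ of a word $w$ is the product of the values of its letters.
\end{defn}

\begin{defn}
A \emph{rule} $u\to v$ consists of two words with the same initial site, final site and value, where $u$ is nonempty. An occurrence of $u$ as a factor is a \emph{hit}, and replacing it by $v$ is a \emph{down jump}. A word with no hit is an \emph{avoider}.
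\end{defn}

\begin{defn}
Such a graph and a finite set of rules form a \emph{system} for $G$ if the following hold.
\begin{itemize}
\item[(S1)] For all sites $p,q$, every element of $G$ is the value of a word from $p$ to $q$.
\item[(S2)] There is no infinite sequence of down jumps.
\item[(S3)] Two avoiders with the same initial site, final site and value are equal.
\end{itemize}
\end{defn}

A system with one site is exactly a finite complete rewriting system presenting $G$. For example, a free group with finite basis $S$ has its \emph{standard system}, with letters $S^{\pm1}$ and with rules deleting $ss^{-1}$ for $s\in S^{\pm1}$.

In writing a rule, we use $[g]$ for a fixed word of value $g$, taken from the system being enlarged, with whichever endpoints the rule requires.

\begin{defn}
Let $C\le G$, and let $o$ be a site of a system. An \emph{anchored word} is an expression $\an w$, where $w$ begins at $o$. Consider finitely many extra rules $\an u\to\an v$, where $u$ is nonempty, $u$ and $v$ end at the same site, and $C\bar u=C\bar v$. They apply only at the start of an anchored word. An avoider from $o$ to which none of them applies is \emph{stripped}. We call them \emph{stripping rules for $C$ at $o$} if the following hold.
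\begin{itemize}
\item[(P1)] No anchored word admits an infinite sequence of down jumps, using both kinds of rule.
\item[(P2)] Two stripped words $w,w'$ with the same final site and with $C\bar w=C\bar w'$ are equal.
\end{itemize}
\end{defn}

For example, in the standard system on $\{a,b\}$, the rules $\an a^{\pm1}\to\an$ are stripping rules for $\gen a$. The trivial subgroup needs no stripping rules. By (P2), a stripped loop with value in $C$ is empty.

\begin{defn}
A subgroup $C\le G$ is \emph{strippable} if some system for $G$ has stripping rules for $C$. It is \emph{extendable} if there is an element $z$ of infinite order such that $\gen{C,z}=C*\gen z$ and this subgroup is strippable.
\end{defn}

Conjugating all values shows that a conjugate of a strippable subgroup is strippable.

\begin{defn}
When $G$ is an \emph{HNN extension} of $H$, we write $t$ for the stable letter and $C_+,C_-\le H$ for the edge groups, with $t^{-1}C_+t=C_-$. Thus $C_\eps t^\eps=t^\eps C_{-\eps}$ for each sign $\eps$. An expression $h_0t^{\eps_1}h_1\cdots t^{\eps_n}h_n$ with $h_i\in H$ is \emph{reduced} if no $i$ has both $\eps_{i+1}=-\eps_i$ and $h_i\in C_{-\eps_i}$.
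\end{defn}

We use the following standard facts \cite{LS,Se}. By Britton's lemma, two reduced expressions for one element have the same signs, the same coset $h_0C_{\eps_1}$, and the same coset $C_{-\eps_n}h_n$. The \emph{Bass--Serre tree} has vertices $gH$ and directed edges from $gH$ to $gtH$. A reduced expression for $g$ traces the geodesic from $H$ to $gH$.

Figure \ref{tools} summarizes the results about HNN extensions that we will need.

\begin{figure}[ht]
\centering
\begin{tabular}{|p{6.3cm}|p{5.3cm}|l|}
\hline
assumption in $H$ & conclusion in $G$ & result\\ \hline
$C_+$, $C_-$ and $C$ are strippable & $C$ is strippable & Prop.\ \ref{left}\\ \hline
$C_+$ and $C_-$ are strippable & finitely generated subgroups acting freely on the tree are strippable & Prop.\ \ref{freeact}\\ \hline
$C_\pm=1$ and $M_0$ is strippable & $\gen{M_0,t}$ is strippable & Cor.\ \ref{freeprod}\\ \hline
$M_0$ and each $C_\eps$ lie compatibly in a strippable free subgroup & $\gen{M_0,t}$ is strippable & Thm.\ \ref{mixed}\\ \hline
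$C_-$ is strippable, and $C_+$ is a nontrivial proper free factor of a strippable free subgroup & there is a system with one site & Thm.\ \ref{remove}\\ \hline
\end{tabular}
\caption{Passing from $H$ to an HNN extension $G$. Free subgroups have finite rank.}
\label{tools}
\end{figure}

\section{Magnus Subgroups}\label{secmagnus}

Throughout this section, $G=\gen{X\mid r}$, where $X$ is finite and $r$ is nonempty and cyclically reduced. If the generator $e$ occurs in $r$, we write $M_e$ for the subgroup generated by $X\setminus\{e\}$. By Magnus's Freiheitssatz \cite{LS}, it is free on that set. We will prove the following statement by induction on the length of $r$, for all $X$ and $e$ at once.
\begin{quote}
$(*)$ The subgroup $M_e$ is strippable. If $|X|\ge3$ and $M_e\ne G$, then $M_e$ is also extendable.
\end{quote}

\subsection{Splitting Along a Homomorphism}

Let $\chi\colon G\to\Z$ be surjective. After inverting some generators, we may assume that $\chi(x)\ge0$ for all $x\in X$. Let $\Gamma$ be the graph with vertex set $\Z$ and with an edge $x_i$ from $i$ to $i+\chi(x)$ for all $x\in X$ and $i\in\Z$. It covers the rose on $X$. The relator lifts to a cyclically reduced closed path $\tilde r$, which we may translate as we like.

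\begin{defn}
Let $D\subset\Gamma$ be a connected subgraph which contains $\tilde r$ and has vertex set $\{0,\dots,n\}$, where $n\ge1$. Suppose that, for each $x$, the indices $i$ with $x_i\in D$ form a nonempty interval. Obtain $D_+$ by deleting the vertex $n$ and the last $x$-edge for each $x$. Obtain $D_-$ by deleting the vertex $0$ and the first $x$-edge for each $x$. We call $D$ a \emph{window} if $D_+$ and $D_-$ are connected and neither contains $\tilde r$.
\end{defn}

The shift $i\mapsto i+1$ carries $D_+$ onto $D_-$.

\begin{lem}\label{split}
Let $D$ be a window, and let $H$ be the quotient of $\pi_1(D)$ by the normal closure of $\tilde r$. Then $G$ is an HNN extension of $H$ in which $C_\eps=\pi_1(D_\eps)$, the stable letter acts by the shift, and $\chi(H)=0$.

Suppose that a spanning tree of $D$ contains a spanning tree of $D_\eps$ and an edge of $\tilde r$. Collapsing it presents $H$ with one cyclically reduced relator, which is shorter than $r$ and involves a generator outside $D_\eps$.
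\end{lem}
\begin{proof}
Extend a spanning tree of $D_\eps$ to one of $D$. The union of this tree with $D_\eps$ is $D_\eps$ with trees attached, so it cannot contain $\tilde r$. Thus $\tilde r$ uses an edge outside both. Collapsing a tree keeps a closed path cyclically reduced. This proves the second assertion. By the Freiheitssatz, it also shows that $\pi_1(D_\eps)$ embeds in $H$.

Now glue $D_+\times[0,1]$ to $D$, by the inclusion at one end and by the shift at the other. The resulting space maps onto the rose on $X$. The preimage of the vertex is an arc, and the preimage of an open edge is the product of that edge with an arc or a point. So the map is a homotopy equivalence. It sends $\tilde r$ to $r$, and van Kampen's theorem gives the splitting. Closed paths in $\Gamma$ represent elements of $\ker\chi$, so $\chi(H)=0$.
\end{proof}

\subsection{Relators in at Most Two Generators}

\begin{lem}\label{twosplit}
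Suppose that $X=\{a,b\}$ and that both generators occur in $r$. For each surjection $\chi\colon G\to\Z$, the group $G$ is an HNN extension of a group $H$ with $\chi(H)=0$. Each $C_\eps$ has the form $M_e$ in some one-relator presentation of $H$ whose relator is shorter than $r$.

If $\chi(a)=1$ and $\chi(b)=0$, then $H=\gen{b_0,\dots,b_n\mid r'}$, where $n\ge1$, $b_i=a^iba^{-i}$, and $r'$ involves both $b_0$ and $b_n$. In this case $C_+=\gen{b_0,\dots,b_{n-1}}$ and $C_-=\gen{b_1,\dots,b_n}$.
\end{lem}
\begin{proof}
Translate $\tilde r$ so that its least vertex is $0$, and let $n\ge1$ be its greatest vertex. Let $D$ be the subgraph induced on $\{0,\dots,n\}$. Then $D_+$ and $D_-$ are induced on intervals of $n$ vertices, and neither contains $\tilde r$.

We check connectivity. Put $p=\chi(a)$ and $q=\chi(b)$. If $\{p,q\}=\{0,1\}$, every interval induces a connected graph. Otherwise $p$ and $q$ are positive and coprime. An interval of $p+q$ vertices then induces a single cycle, traced by adding $p$ modulo $p+q$. Shorter intervals induce forests, so $n+1\ge p+q$. An interval of $p+q-1$ vertices induces a path, and longer intervals induce connected graphs. Hence $D$ is a window.

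The graph $D$ has one vertex and two edges more than $D_\eps$. The path $\tilde r$ enters the extra vertex along an edge from $D_\eps$. Add this edge to a spanning tree of $D_\eps$ and apply Lemma \ref{split}. Exactly one generator lies outside $D_\eps$, so $C_\eps$ has the required form. If $\chi(a)=1$ and $\chi(b)=0$, the tree consists of the $a$-edges, which gives the last statement.
\end{proof}

\begin{prop}\label{twoletters}
Suppose that $(*)$ holds for relators shorter than $r$, and that at most two generators occur in $r$. Then $(*)$ holds for $r$.
\end{prop}
\begin{proof}
First assume that every generator occurs in $r$. If $X=\{e\}$, then $M_e$ is trivial and $G$ is cyclic of some finite order $k$. The rule deleting $e^k$ gives a system.

If $X=\{b,e\}$, then $G$ has a surjection $\chi$ onto $\Z$. Split $G$ by Lemma \ref{twosplit}. The edge groups are strippable in $H$ by the inductive hypothesis. If $\chi(b)\ne0$, then $\gen b$ acts freely on the tree, and Proposition \ref{freeact} applies. If $\chi(b)=0$, then $\gen b$ lies in the free group $C_+$. It is strippable in $H$ by Lemma \ref{head}, and so in $G$ by Proposition \ref{left}.

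In general, add the generators that do not occur in $r$ one at a time, using Corollary \ref{freeprod}. If $|X|\ge3$, at least one is added. If also $M_e\ne G$, then the subgroup was proper before the last addition, and the same corollary shows that $M_e$ is extendable.
\end{proof}

\subsection{Relators in at Least Three Generators}

\begin{lem}\label{threesplit}
Suppose that $e$ and at least two other generators occur in $r$. Then $G$ is an HNN extension of a group $H=\gen{S_0\cup\{e_\alpha,\dots,e_\beta\}\mid r'}$, where $r'$ is cyclically reduced, is shorter than $r$, and involves $e_\alpha$ and $e_\beta$. Moreover, $|S_0|\ge2$, and there are nonempty proper subsets $U_+,U_-$ of $S_0$ such that
\[
C_+=\gen{U_+,e_\alpha,\dots,e_{\beta-1}},\qquad C_-=\gen{U_-,e_{\alpha+1},\dots,e_\beta},
\]
\[
t^{-1}\gen{U_+}t=\gen{U_-},\qquad M_e=\gen{S_0,t}.
\]
\end{lem}
\begin{proof}
The equation $\chi(r)=0$ is a single linear condition. So there is a surjection $\chi\colon G\to\Z$ which vanishes on $e$ and on all generators not occurring in $r$.

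For an interval $I$, let $Y[I]$ be the subgraph of $\Gamma$ induced on $I$, with the $e$-edges removed. It is connected when $I$ is long enough. Indeed, $Y[\Z]$ is connected, so translates of a fixed path from $0$ to $1$ join all vertices far from the ends of $I$. The other vertices reach these along the edges of any generator $x$ with $\chi(x)>0$.

Take $n$ large, and place the vertices of $\tilde r$ inside $[1,n-1]$. Let $e_\alpha$ and $e_\beta$ be the $e$-edges of least and greatest index in $\tilde r$. Then $D=Y[0,n]\cup\{e_\alpha,\dots,e_\beta\}$ is a window. Some edge of $\tilde r$ has distinct endpoints. Choose a spanning tree of $Y[1,n-1]$ containing it, and join each of $0$ and $n$ to this tree by one edge. Lemma \ref{split} applies to the resulting tree for both signs.

Let $S_0$, $U_+$ and $U_-$ be the sets of non-tree edges of $Y[0,n]$, $Y[0,n-1]$ and $Y[1,n]$. Lengthening a long interval by one vertex adds $|X|-1\ge2$ edges. This gives the claims about the sizes of these sets. Take the base vertex $1$, and represent $t^{-1}$ by a path from $1$ to $2$ in $Y[1,n-1]$. The shift gives $t^{-1}\gen{U_+}t=\gen{U_-}$. Finally, the homotopy equivalence in the proof of Lemma \ref{split}, applied to $Y[0,n]$ and the rose on $X\setminus\{e\}$, gives $M_e=\gen{S_0,t}$.
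\end{proof}

\begin{thm}\label{magnus}
Statement $(*)$ holds for every relator.
\end{thm}
\begin{proof}
We induct on the length of $r$. By Proposition \ref{twoletters}, we may assume that Lemma \ref{threesplit} applies. Let $S_+$ consist of all generators of $H$ except $e_\beta$, and let $S_-$ consist of all except $e_\alpha$. Each $S_\eps$ freely generates a subgroup of $H$, which is strippable by the inductive hypothesis. Let $T_\eps\subset S_\eps$ be the displayed basis of $C_\eps$, and put $M_0=\gen{S_0}$. Inside the free group $\gen{S_\eps}$ we have $M_0\cap C_\eps=\gen{U_\eps}$. So Theorem \ref{mixed} shows that $M_e=\gen{M_0,t}$ is strippable.

Now let $M_e\ne G$. To get extendability from Theorem \ref{mixed}, we need for each sign a reduced word $x_\eps$ whose first letter is outside $S_0^{\pm1}$ and whose last letter is outside $T_\eps^{\pm1}$.

If $\alpha<\beta$, choose $s_\eps\in S_0\setminus U_\eps$, and take $x_+=e_\alpha s_+$ and $x_-=e_\beta s_-$.

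If $\alpha=\beta$, then $M_0$ is the subgroup $M_{e_\alpha}$ of $H$. It is proper because $M_e\ne G$, and $H$ has at least three generators. By the inductive hypothesis, some $M_0*\gen{z_0}$ is strippable in $H$. Apply Theorem \ref{mixed} with both $S_+$ and $S_-$ replaced by $S_0\cup\{z_0\}$, and with $x_+=x_-=z_0$.
\end{proof}

\section{Systems with One Site}\label{secmain}

The systems of Section \ref{secmagnus} have many sites. Theorem \ref{remove} gets rid of them whenever an edge group has room to grow inside a strippable free subgroup. For some two-generator groups there is no such room, and we give direct constructions.

\subsection{Solvable Baumslag--Solitar Groups}

\begin{lem}\label{bszero}
Let $H_0=\gen{b,d\mid d^{-1}bd=b^N}$, where $N=1$ or $N\ge4$. There is a one-site system for $H_0$ with stripping rules for $\gen d$ and for every subgroup of $\gen b$.
\end{lem}
\begin{proof}
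In both cases we apply Proposition \ref{left} to the standard system for $\gen b$. By Lemma \ref{free}, this takes care of the subgroups of $\gen b$.

If $N=1$, use $c=bd$ as the stable letter. The rules are free cancellation and $c^{\pm1}b^{\pm1}\to b^{\pm1}c^{\pm1}$, with independent signs for the two letters. For $\gen d$, add $\an b\to\an c$ and $\an b^{-1}\to\an c^{-1}$. These lower the number of $b$-letters, which no rule raises. The stripped words are the powers of $c$, one for each coset.

If $N\ge4$, use $d$ as the stable letter. For $\gen{b^N}\le\gen b$ use the stripping rules $\an b^{N-1}\to\an b^{-1}$ and $\an b^{-2}\to\an b^{N-2}$. They lower the total weight when $b$ has weight $1$ and $b^{-1}$ has weight $N-2$. The rules for $H_0$ are then free cancellation and
\[
d^{-1}b^{\pm1}\to b^{\pm N}d^{-1},\qquad db^{N-1}\to bdb^{-1},\qquad db^{-2}\to b^{-1}db^{N-2}.
\]
For $\gen d$, add
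\[
\an d^{\pm1}\to\an,\qquad \an b^{N-1}\to\an bdb^{-1},\qquad \an b^{-2}\to\an b^{-1}db^{N-2}.
\]
If $w$ is stripped and $l>0$, then $d^lw$ is an avoider which is not stripped. So (S3) implies (P2).

For (P1), suppose there is an infinite sequence of down jumps. No rule creates a letter $d^{-1}$, so their number is eventually constant. By Lemma \ref{delete}, the part of the word after the first $d^{-1}$ is then changed only finitely often. So we may assume that $d^{-1}$ does not occur. Give $d$ weight $0$. Cancellation lowers the weight and all other rules preserve it, so eventually there is no cancellation. From then on, the number of maximal nonempty blocks of $b$-letters never falls. It is bounded by the weight, and the last two stripping rules raise it. So those rules are used only finitely often. What remains contradicts Lemma \ref{delete}.
\end{proof}

\begin{prop}\label{bs}
Let $H=\gen{b,s\mid s^{-1}bs=b^m}$ with $m\ne0$. There is a one-site system for $H$ with stripping rules for $\gen b$ and for $\gen s$.
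\end{prop}
\begin{proof}
Since $H=\Z[1/m]\rtimes\Z$, the subgroup $H_0$ generated by $b$ and $d=s^2$ has index two. It is the group of Lemma \ref{bszero} with $N=m^2$. Add to its system a letter $s$, the rule $ss\to[d]$, and a rule $xs\to s[s^{-1}\bar xs]$ for each old letter $x$. The avoiders are the words $w$ and $sw$, where $w$ is an old avoider.

For $\gen s$, use the stripping rules for $\gen d$ together with $\an s\to\an$. For $\gen b$, use its old stripping rules, together with $\an su\to\an sv$ for each old stripping rule $\an u\to\an v$ of $s^{-1}\gen bs=\gen{b^m}$. Conditions (S3) and (P2) follow from those for $H_0$. Cutting at the letters $s$, a sweep from the left (Lemma \ref{sweep}) gives (S2) and (P1).
\end{proof}

\subsection{Cyclic Edge Groups}

\begin{lem}\label{schottky}
Consider an HNN extension in which both edge groups are proper subgroups of the base. If an element $a$ fixes no vertex of the tree, then there is an element $z$ such that $\gen{a,z}$ is free on $\{a,z\}$ and acts freely on the tree.
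\end{lem}
\begin{proof}
A \emph{half-tree} is a component left by deleting an edge. An element which maps a half-tree properly into itself has unbounded orbits, and so fixes no vertex.

Every vertex has at least two incoming and two outgoing edges. Choose a vertex $u$ at distance one from the axis of $a$. Let $W$ be the half-tree containing $u$ that is cut off by the edge from $u$ to the axis. Choose directed edges $(u_-,u)$ and $(u,u_+)$ inside $W$, and let $W_-$ and $W_+$ be the half-trees containing $u_-$ and $u_+$ that they cut off. The group is transitive on directed edges, so some $z$ maps the first edge to the second. Then $z^\eps$ maps the complement of $W_{-\eps}$ onto $W_\eps$. In particular, no nontrivial power of $z$ fixes a vertex.

For $l\ne0$, the set $a^lW$ is disjoint from $W$. So for $k,l\ne0$, the element $z^ka^l$ maps $W$ into $W_+$ or $W_-$. Every nontrivial element of the abstract free group on $a,z$ is conjugate to a power of $a$, a power of $z$, or a product of such elements. None of these fixes a vertex.
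\end{proof}

\begin{prop}\label{cyclic}
Let $H=\gen{a,b\mid r}$, where $r$ is cyclically reduced and involves both generators. Then $G=\gen{H,t\mid t^{-1}at=b}$ has a one-site system.
\end{prop}
\begin{proof}
By Theorem \ref{magnus}, both $\gen a$ and $\gen b$ are strippable in $H$. Choose a surjection $\chi\colon H\to\Z$. By symmetry, assume that $\chi(a)\ne0$. Lemma \ref{twosplit} writes $H$ as an HNN extension of a group $H_1$ with edge groups $E_+$ and $E_-$. These are free, and they are strippable in $H_1$ by Theorem \ref{magnus}. There are four cases.
\begin{enumerate}
\item Both edge groups are proper. By Lemma \ref{schottky} and Proposition \ref{freeact}, some free subgroup $\gen a*\gen z$ is strippable in $H$. Apply Theorem \ref{remove}.
\item One edge group equals $H_1$, and $\chi(b)\ne0$. Then $H_1$ is free, and both $\gen a$ and $\gen b$ act freely on the tree of $H$. By Lemma \ref{free} and Proposition \ref{freeact}, a one-site system for $H$ has stripping rules for each of them. Apply Proposition \ref{left}.
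\item We have $\chi(b)=0$, and $n\ge2$ in Lemma \ref{twosplit}. Then $\gen b$ is a proper free factor of $E_+$, which is strippable in $H$ by Proposition \ref{left}. Apply Theorem \ref{remove} with $t^{-1}$ as the stable letter.
\item One edge group equals $H_1$, $\chi(b)=0$, and $n=1$. Then $H_1$ is infinite cyclic, generated by $b_0$ or by $b_1$. Hence $H=\gen{b,s\mid s^{-1}bs=b^m}$ for some $m\ne0$, where $s=a^{\pm1}$. Apply Propositions \ref{bs} and \ref{left}.\qedhere
\end{enumerate}
\end{proof}

\subsection{Arbitrary Relators}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G=\gen{X\mid r}$ with $r$ cyclically reduced. A free product with $\Z$ is an HNN extension with trivial edge groups. So, by Proposition \ref{left}, we may discard the generators that do not occur in $r$. If at most one remains, the group is finite cyclic and we are done.

Suppose that at least three remain. Split $G$ by Lemma \ref{threesplit}. Then $C_+$ is a nontrivial proper free factor of $M_{e_\beta}\le H$, and $C_-$ is a finitely generated subgroup of $M_{e_\alpha}\le H$. By Theorem \ref{magnus} and Lemma \ref{head}, the hypotheses of Theorem \ref{remove} hold.

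Suppose that exactly two remain. By the Euclidean algorithm, we may choose a basis $\{a,b\}$ of the free group in which $a$ has exponent sum zero in $r$. Reduce $r$ cyclically. If a generator no longer occurs, we are done as before. Otherwise, Lemma \ref{twosplit} splits $G$ over $H=\gen{b_0,\dots,b_n\mid r'}$.

If $n=1$, apply Proposition \ref{cyclic}. If $n\ge2$ and $C_+=H$, then $H$ is free, and we apply Lemma \ref{free} and Proposition \ref{left}. If $n\ge2$ and $C_+\ne H$, then Theorem \ref{magnus} shows that $C_+$ is extendable and $C_-$ is strippable. So Theorem \ref{remove} applies.
\end{proof}

\begin{rem}
In particular, every finitely generated one-relator group has a set of unique normal forms defined by finitely many forbidden factors. It is also autostackable, as is every group with a finite complete rewriting system \cite{BHH}.
\end{rem}

\section{General Results}\label{secgen}

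Nothing in this section is special to one-relator groups. We show how to add sites to a system (Subsection \ref{subsites}), how to sort the syllables of an HNN extension (Subsections \ref{subone} and \ref{subboth}), and how to return to a single site (Subsection \ref{subremove}). Condition (S1) will always be clear.

\subsection{Adding Sites}\label{subsites}

\begin{lem}\label{delete}
Condition (S2) still holds if we may also delete the first or last letter of a word. Condition (P1) still holds if we may also delete the last letter.
\end{lem}
\begin{proof}
An infinite sequence of steps contains infinitely many down jumps. The same down jumps can be made with the deleted letters left in place.
\end{proof}

\begin{lem}\label{sweep}
Consider a sequence of steps on a word cut into a fixed number of segments. Suppose that each step works on one segment and changes no other, except perhaps its left neighbor. Suppose also that no segment can be worked on infinitely often while it receives no changes from its right neighbor. Then the sequence is finite. The same holds with left and right exchanged.
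\end{lem}
\begin{proof}
The last segment is worked on finitely often. After that, the same is true of the segment before it, and so on.
\end{proof}

We call this a \emph{sweep from the right}, and its mirror image a \emph{sweep from the left}. We will cut at letters whose number no rule raises. In an infinite sequence that number is eventually constant, so the lemma applies.

\begin{lem}\label{free}
The standard system for a free group has stripping rules for every finitely generated subgroup $C$.
\end{lem}
\begin{proof}
For each right coset $c$, let $w_c$ be its least word, ordered by length and then lexicographically. These words form a spanning tree of the Schreier graph. Since $C$ is finitely generated, only finitely many edges lie outside the tree. For each such edge from $c$ to $cx$, in either orientation, take the rule $\an w_cx\to\an w_{cx}$. Every rule makes a word smaller, which gives (P1). A stripped word traces a reduced path in the tree, so it is some $w_c$. This gives (P2).
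\end{proof}

\begin{defn}
Suppose that a system for $H$ has stripping rules, at a site $\omega$, for a free subgroup $K$ with finite basis $S$. To \emph{add a head}, we add a site $\kappa$, a letter from $\kappa$ to itself for each $s\in S^{\pm1}$, and letters $k\colon\kappa\to\omega$ and $k'\colon\omega\to\kappa$ of value $1$. We add rules deleting $ss^{-1}$, $kk'$ and $k'k$, as well as
\[
k's\to[s]k',\qquad ku\to ykv.
\]
Here $\an u\to\an v$ runs over the stripping rules, and $y$ is the reduced word in $S^{\pm1}$ of value $\bar u\bar v^{-1}$.
\end{defn}

\begin{lem}\label{head}
Adding a head gives a system for $H$. Its avoiders from an old site are the words $w$ and $wk'$, where $w$ is an old avoider. Its avoiders from $\kappa$ are the words
\[
y,\qquad yk\rho,\qquad yk\rho k',
\]
where $y$ is a reduced word in $S^{\pm1}$ and $\rho$ is stripped, with $\rho$ nonempty in the third form. Any stripping rules for a subgroup $C$ in the standard system for $K$ are stripping rules for $C$ at $\kappa$. In particular, finitely generated subgroups of $K$ are strippable in $H$.
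\end{lem}
\begin{proof}
Cut at the letters $k$ and $k'$. A segment after $k$ is rewritten as an anchored word of the old system. A segment after $k'$ only gets shorter when it is worked on. A sweep from the right gives (S2) and (P1).

In an avoider, no letter can follow $k'$. This gives the list. For an avoider from $\kappa$, the final site and the coset of $K$ determine $\rho$, where we count $\rho$ as empty in the first form. The value then determines $y$, and so does the coset of $C$ if $y$ is stripped. Conditions (S3) and (P2) follow.
\end{proof}

\begin{defn}
Let $\cS_1$ and $\cS_2$ be disjoint systems for $H$, with chosen sites $o_1$ and $o_2$. Their \emph{right join} has, for each site $q$, a new letter $j_q$ of value $1$. It ends at $q$ and begins at the chosen site of the other system. For each letter $x\colon q\to q'$ there is a new rule
\[
j_qx\to[\bar x]j_{q'}\quad\text{if $x$ is old},\qquad j_qx\to[1]\quad\text{if $x$ is new}.
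\]
The bracketed words lie in the system where $j_q$ begins.

The \emph{left join} is defined symmetrically. It has a letter $i_p$ of value $1$ from each site $p$ to the chosen site of the other system. For $x\colon p\to q$, its rules are $xi_q\to i_p[\bar x]$ if $x$ is old, and $xi_q\to[1]$ if $x$ is new.
\end{defn}

We usually omit the subscripts of $i$ and $j$.

\begin{lem}\label{join}
Both joins are systems for $H$. The avoiders of the right join are the words $w$ and $wj$, and those of the left join are the words $w$ and $iw$, where $w$ is an avoider of $\cS_1$ or $\cS_2$.

Stripping rules of either system remain stripping rules in the right join. If each $\cS_l$ has stripping rules for $C$ at $o_l$, then the left join has stripping rules for $C$ at $o_1$. They are those of $\cS_1$, together with $\an iu\to\an iv$ for each stripping rule $\an u\to\an v$ of $\cS_2$.
\end{lem}
\begin{proof}
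Cut at the new letters. Using Lemma \ref{delete}, sweep from the right for the right join and from the left for the left join. This gives (S2) and (P1). In an avoider nothing follows a letter $j$, and nothing precedes a letter $i$. The endpoints determine whether such a letter is present. So (S3) and (P2) reduce to the same conditions in $\cS_1$ and $\cS_2$.
\end{proof}

Thus any finitely many strippable subgroups have stripping rules in a common system.

\subsection{Sorting in One Direction}\label{subone}

From now on, $G$ is an HNN extension of $H$. We build systems for $G$ by adding letters of value $t^{\pm1}$, which we call \emph{bars}. The bars cut a word into \emph{syllables}.

\begin{prop}\label{left}
Suppose that a system for $H$ has stripping rules for $C_\eps$ at a site $o_\eps$, for both signs. Then it extends to a system for $G$ with the same sites. Stripping rules for any $C\le H$ remain stripping rules for $C$ in $G$.
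\end{prop}
\begin{proof}
Add bars $t^\eps\colon o_\eps\to o_{-\eps}$ and rules deleting $t^\eps t^{-\eps}$. For each stripping rule $\an u\to\an v$ of $C_{-\eps}$, add
\[
t^\eps u\to[t^\eps\bar u\bar v^{-1}t^{-\eps}]\,t^\eps v.
\]
Each syllable after a bar is rewritten as an anchored word. So a sweep from the right gives (S2) and (P1).

In an avoider, every syllable after a bar is stripped. A syllable between $t^\eps$ and $t^{-\eps}$ is a nonempty stripped loop, so its value is outside $C_{-\eps}$. Hence avoiders give reduced expressions.

Let $w$ and $w'$ be avoiders with the same final site and with $H\bar w=H\bar w'$. By Britton's lemma they have the same signs. If there is a bar, their last syllables lie in the same coset of the edge group, and so are equal by (P2). Delete the last syllable and bar, and repeat. We find that
\begin{equation}\label{agree}
\text{$w$ and $w'$ agree from their first bars onward.}
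\end{equation}
This reduces (S3) and (P2) to the first syllable, where they hold by hypothesis.
\end{proof}

\begin{prop}\label{freeact}
Under the hypothesis of Proposition \ref{left}, $G$ also has a system with the same sites in which there are stripping rules for every finitely generated subgroup $K$ acting freely on the tree.
\end{prop}
\begin{proof}
Take the system of Proposition \ref{left}, reverse each letter, invert its value, and read all rules backward. This is again a system for $G$. Fix a site $o$. By \eqref{agree}, for each vertex $y\ne H$ of the tree $T$ there is exactly one avoider $u_y$ which begins at $o$, ends with a bar, and has $\bar u_yH=y$.

The graph $K\backslash T$ has fundamental group $K$. Choose a spanning tree of it consisting of shortest paths from the image of $H$. It omits only finitely many edges. Lift it to a subtree $T_0$ containing $H$. Then $T_0$ contains exactly one vertex of each $K$-orbit, and no vertex of that orbit is closer to $H$. Only finitely many vertices $y$ outside $T_0$ are adjacent to $T_0$. For each of them, take $f\in K$ with $fy\in T_0$, and add the rule $\an u_y\to\an v_y$. Here $v_y$ is the avoider with the same endpoints as $u_y$ and with value $f\bar u_y$.

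The geodesic of a stripped word stays in $T_0$. So if $w,w'$ are stripped and $\bar w'=f\bar w$ with $f\in K$, then $f$ fixes $\bar wH$. Hence $f=1$, and (P2) follows.

No rule raises the number of bars, so for (P1) we may assume that it is constant. Suppose that we use a stripping rule with $n$ bars on each side. The prefix ending at the $n$-th bar is then an avoider whose geodesic lies in $T_0$. Ordinary down jumps leave this prefix alone, because a hit containing exactly one bar ends with that bar. So the next stripping rule used has more than $n$ bars. Stripping rules are therefore used only finitely often, and (S2) finishes the proof.
\end{proof}

\begin{defn}
Let $M_0\le H$ satisfy $t^{-1}(M_0\cap C_+)t=M_0\cap C_-$. A \emph{detour} is a pair $x_+,x_-\in H$ such that $x_\eps\notin M_0C_\eps$ and $M_0\cap x_\eps C_\eps x_\eps^{-1}=1$. Given a detour, we put $z=x_+tx_-^{-1}$.

Let $Z$ be either $\{t\}$ or, given a detour, $\{t,z\}$. The vertices $my^{\pm1}H$ with $m\in M_0$ and $y\in Z$ are the \emph{inner} neighbors of $H$. An element $g$ is \emph{outward} if the geodesic from $H$ to $gH$ contains no inner neighbor.
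\end{defn}

\begin{lem}\label{outward}
If $f\in\gen{M_0,Z}$ and both $g$ and $fg$ are outward, then $f\in M_0$. Given a detour, $z$ has infinite order and $\gen{M_0,t,z}=\gen{M_0,t}*\gen z$.
\end{lem}
\begin{proof}
Write $f=m_0y_1^{\eps_1}m_1\cdots y_n^{\eps_n}m_n$, with $m_l\in M_0$, $y_l\in Z$, and $n$ least. This traces a walk of length $n$ from $H$ to $fH$. It backtracks only if $y_l^{-\eps_l}H=m_ly_{l+1}^{\eps_{l+1}}H$ for some $l$. By the definition of a detour, this forces $y_{l+1}=y_l$ and $\eps_{l+1}=-\eps_l$. It also forces $m_l=1$ if $y_l=z$, and $m_l\in C_{-\eps_l}$ if $y_l=t$. Either way $y_l^{\eps_l}m_ly_l^{-\eps_l}\in M_0$, against the choice of $n$. So the walk is a geodesic.

Both shortenings are valid in the abstract free product $\gen{M_0,t}*\Z$. So a nontrivial element of that free product either lies in $M_0$ or moves the vertex $H$. This proves the second claim.

If $n\ge1$, the last step of the walk comes from the $f$-translate of an inner neighbor. Since $g$ is outward, we can continue from $fH$ to $fgH$ without backtracking. The first step goes to an inner neighbor, so $fg$ is not outward. Hence $n=0$.
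\end{proof}

\begin{cor}\label{freeprod}
If $M_0$ is strippable in $H$, then $M_0*\gen t$ is strippable in $H*\gen t$. If $M_0\ne H$, it is also extendable.
\end{cor}
\begin{proof}
Apply Proposition \ref{left} with trivial edge groups, taking $o_+=o_-$ to be the site of the stripping rules for $M_0$. For $Z=\{t\}$, add the rules $\an t^{\pm1}\to\an$. If $M_0\ne H$, there is a nonempty stripped loop $\xi$, and $x_+=x_-=\bar\xi$ is a detour. For $Z=\{t,z\}$, also add $\an\xi t^{\pm1}\to\an\xi$.

The new rules preserve cosets of $\gen{M_0,Z}$. They lower the number of bars, so (P1) holds. A stripped loop with value in $M_0$ is empty, and one with value in $M_0\bar\xi$ equals $\xi$. So a word to which no rule applies has outward value. By Lemma \ref{outward}, (P2) reduces to (P2) for $M_0$.
\end{proof}

\subsection{Sorting from Both Ends}\label{subboth}

To strip $\gen{M_0,t}$ when the edge groups are nontrivial, we must notice when the first syllable lies in $M_0C_\eps$. No bounded prefix reveals this. We therefore push edge groups to the right across the first few bars, and to the left across all later ones.

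In this subsection we assume the following.
\begin{itemize}
\item For each sign, $S_\eps\subset H$ is a finite basis of a strippable free subgroup $K_\eps$.
\item A subset $T_\eps\subset S_\eps$ generates $C_\eps$.
\item A subset $S_0\subset S_+\cap S_-$ generates a group $M_0$ with $t^{-1}(M_0\cap C_+)t=M_0\cap C_-$.
\end{itemize}

We begin with a system $\cQ$ for $H$. Let $\cH_\eps$ be obtained by adding a head for $K_\eps$, with sites $\kappa_\eps,\omega_\eps$ and letters $k_\eps,k'_\eps$ as in Lemma \ref{head}. Let $\cP$ be the left join of $\cH_+$ and $\cH_-$ at $\kappa_+$ and $\kappa_-$. Let $\cL$ be a further system for $H$, with stripping rules for $C_\eps$ at a site $o_\eps$ for both signs. It exists by Lemmas \ref{head} and \ref{join}. Finally, let $\cQ$ be the right join of $\cP$ and $\cL$, at $\omega_+$ and any site of $\cL$.

We call the letters $k_\eps$, $k'_\eps$, $i$ and $j$ added in forming $\cH_\pm$, $\cP$ and $\cQ$ \emph{special}. No letter of $\cL$ is special. In the rules $jx\to[\bar x]j$ of $\cQ$, we choose the loop $[\bar x]$ without special letters.

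By Lemma \ref{join}, $\cQ$ has stripping rules for $C_\eps$ at $o_\eps$. It also has stripping rules for $M_0$ at $\kappa_+$, namely
\begin{equation}\label{mzero}
\an s\to\an,\qquad \an is\to\an i\qquad(s\in S_0^{\pm1}).
\end{equation}

\begin{defn}
The \emph{mixed extension} of $\cQ$ has three bars of value $t^\eps$ for each sign:
\[
\tau^\eps\colon\kappa_\eps\to\kappa_{-\eps},\qquad \sigma^\eps\colon\omega_\eps\to o_{-\eps},\qquad \lambda^\eps\colon o_\eps\to o_{-\eps}.
\]
It has the rules of $\cQ$ and the following ones.
\begin{itemize}
\item[(R1)] $\sigma^\eps u\to[c]\sigma^\eps v$ and $\lambda^\eps u\to[c]\lambda^\eps v$, for each stripping rule $\an u\to\an v$ of $C_{-\eps}$. Here $c=t^\eps\bar u\bar v^{-1}t^{-\eps}$, and the loop $[c]$ has no special letters.
\item[(R2)] $s\tau^\eps\to\tau^\eps[t^{-\eps}st^\eps]$, for each letter $s\in T_\eps^{\pm1}$ at $\kappa_\eps$.
\item[(R3)] Each of $\tau^\eps\tau^{-\eps}$, $\sigma^\eps\lambda^{-\eps}$ and $\lambda^\eps\lambda^{-\eps}$ is replaced by $[1]$.
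\item[(R4)] $k_\eps\sigma^\eps\to\tau^\eps[1]$ and $k'_\eps\tau^\eps\to\sigma^\eps[1]$.
\item[(R5)] $j\lambda^\eps\to[1]\sigma^\eps$, $\ j\sigma^\eps\to[1]\lambda^\eps$, and $j\tau^\eps\to[1]\lambda^\eps[1]$. The word $[1]$ before the bar contains no letter $j$.
\end{itemize}
\end{defn}

The choice in (R5) is possible because $j$ begins in $\cP$ in the first rule and in $\cL$ in the other two.

\begin{lem}\label{mixedterm}
The mixed extension has no infinite sequence of down jumps. This remains true for anchored words, using the stripping rules of $\cQ$ for any one of $C_+$, $C_-$ and $M_0$.
\end{lem}
\begin{proof}
We prove all four statements together, by induction on the number $n$ of bars. The case $n=0$ is known. Suppose that there is an infinite sequence with $n\ge1$. By the inductive hypothesis, it never uses (R3).

We first show that the first bar changes its kind only finitely often. For this we count special letters in the first syllable, in three stages.
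\begin{enumerate}
\item The number of letters $j$ never rises, so it is eventually constant. After that, (R5) is not used at the first bar, and the rules $jj\to[1]$ are not used in the first syllable.
\item Now the number of letters $i$ never rises, so it too is eventually constant. If it is positive, consider the part of the word before the last $i$ of the first syllable. This part undergoes only down jumps of $\cQ$, possibly anchored, and deletions of its last letter. By Lemma \ref{delete}, it eventually stops changing. After that, no rule with left side $xi$ is used in the first syllable.
\item Now the total number of letters $k_\pm$ and $k'_\pm$ never rises. Using (R4) at the first bar lowers it, so this happens only finitely often.
\end{enumerate}

We may thus assume that the first bar never changes. Suppose it is $\tau^\eps$. Then the first syllable receives nothing, and it loses a letter whenever (R2) is used at that bar. By Lemma \ref{delete}, it eventually stops changing. The rest of the word is then rewritten on its own and has $n-1$ bars, contradicting the inductive hypothesis.

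Suppose instead that the first bar is $\sigma^\eps$ or $\lambda^\eps$. The part after it is rewritten as an anchored word with $n-1$ bars, using the stripping rules for $C_{-\eps}$. By the inductive hypothesis, it eventually stops changing. The first syllable is then rewritten on its own, contradicting the case $n=0$.
\end{proof}

\begin{lem}\label{mixedsys}
The mixed extension is a system for $G$. Consider an avoider from $\kappa_+$ whose first bar has sign $\eps$ and whose first syllable has value in $K_\eps$. It begins with $y\tau^+$ if $\eps=+$, and with $iy\tau^-$ if $\eps=-$. Here $y$ is a reduced word in $S_\eps^{\pm1}$ which does not end in $T_\eps^{\pm1}$.
\end{lem}
\begin{proof}
Consider a syllable of an avoider which begins at a site $p$, has value $h$, and is followed by a bar of sign $\eps$. By Lemma \ref{join} and (R5), it contains no $j$. Lemmas \ref{head} and \ref{join} and the rules (R2) and (R4) leave the following possibilities.
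\begin{enumerate}
\item If $p$ is in $\cL$, then the bar is $\lambda^\eps$.
\item If $p$ is in $\cH_\eps$ and $p\ne\kappa_\eps$, then the bar is $\sigma^\eps$, because the syllable cannot end with $k'_\eps$.
\item Otherwise, remove the initial letter $i$ if $p\ne\kappa_\eps$. Together with the bar, what remains has one of two forms. The first is $y\tau^\eps$, where $y$ is reduced and does not end in $T_\eps^{\pm1}$. Then $h\in K_\eps$. The second is $yk_\eps\rho\,\sigma^\eps$, where $\rho$ is a nonempty loop stripped for $K_\eps$. Then $h\notin K_\eps$.
\end{enumerate}
This proves the assertion about avoiders from $\kappa_+$. It also shows that the kind of the bar depends only on $p$ and $hC_\eps$, and that every bar after a $\sigma$ or a $\lambda$ is a $\lambda$.

Next we check that avoiders give reduced expressions. A syllable between $\tau^\eps$ and a bar of sign $-\eps$ has value outside $C_{-\eps}$, by case 3 and (R3). A syllable after $\sigma^\eps$ or $\lambda^\eps$ is stripped, by (R1). If it is followed by $\lambda^{-\eps}$, it is a nonempty loop by (R3), and so again its value is outside $C_{-\eps}$.

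Now take two avoiders with the same endpoints and value. We induct on the number of bars, the case of none being (S3) for $\cQ$. By Britton's lemma, the avoiders have the same signs and the same first coset $hC_\eps$. So they have the same first bar. If it is $\tau^\eps$, they have the same first syllable, since $hC_\eps$ contains only one reduced word not ending in $T_\eps^{\pm1}$. Delete this syllable and bar, and use the inductive hypothesis. Otherwise, all later bars are of kind $\lambda$ and all later syllables are stripped. Comparing syllables from the right, as in Proposition \ref{left}, shows that the avoiders are equal. This is (S3), and Lemma \ref{mixedterm} gives (S2).
\end{proof}

\begin{thm}\label{mixed}
Under the assumptions of this subsection, $\gen{M_0,t}$ is strippable in $G$. Suppose also that, for each sign, there is a nonempty reduced word $x_\eps$ in $S_\eps^{\pm1}$ whose first letter is outside $S_0^{\pm1}$ and whose last letter is outside $T_\eps^{\pm1}$. Then $\gen{M_0,t}$ is extendable.
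\end{thm}
\begin{proof}
We give stripping rules for $\gen{M_0,Z}$ at $\kappa_+$ in the mixed extension. For $Z=\{t\}$, take \eqref{mzero} and
\[
\an\tau^+\to\an i,\qquad \an i\tau^-\to\an.
\]
Under the extra hypothesis, $mx_\eps c$ is reduced as written for all reduced words $m\in M_0$ and $c\in C_\eps$. So $x_+,x_-$ is a detour. For $Z=\{t,z\}$, take also
\[
\an x_+\tau^+\to\an ix_-,\qquad \an ix_-\tau^-\to\an x_+.
\]
These four rules preserve cosets of $\gen{M_0,Z}$ and lower the number of bars. So Lemma \ref{mixedterm} gives (P1).

We claim that a stripped word has outward value. If not, it has a first bar, of some sign $\eps$, and its first syllable has value in $M_0xC_\eps\subset K_\eps$. Here $x$ is empty or, when $z\in Z$, possibly $x=x_\eps$. Let $y$ be as in Lemma \ref{mixedsys}. By \eqref{mzero}, $y$ does not begin in $S_0^{\pm1}$. The only reduced word in $M_0xC_\eps$ which neither begins in $S_0^{\pm1}$ nor ends in $T_\eps^{\pm1}$ is $x$. So one of the four rules applies, a contradiction.

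Let $w$ and $w'$ be stripped, with the same final site and with $\bar w'=f\bar w$ for some $f\in\gen{M_0,Z}$. By Lemma \ref{outward}, $f\in M_0$. Insert the reduced word for $f$ at the start of $w$, after the initial $i$ if there is one. Since $w$ is stripped, the next letter is neither in $S_0^{\pm1}$ nor a bar. So the result is an avoider, and by (S3) it is $w'$. Since $w'$ is stripped, $f=1$. This proves (P2). By Lemma \ref{outward}, the case $Z=\{t,z\}$ gives extendability.
\end{proof}

\subsection{Removing Sites}\label{subremove}

Forgetting the sites of a system adds a free factor to the group. We will absorb this factor by enlarging the edge groups.

\begin{defn}
Let $\cS$ be a system for $H$, and fix a site $o$. Let $F$ be free on generators $y_p$, one for each site $p\ne o$, and put $y_o=1$. The \emph{collapse} of $\cS$ has one site and the same letters and rules. A letter $x\colon p\to q$ is given the value $y_p^{-1}\bar xy_q\in H*F$. A word of the collapse breaks uniquely into maximal nonempty paths of $\cS$, which we call its \emph{runs}.
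\end{defn}

For a path $\rho$ of $\cS$, the symbol $\bar\rho$ still denotes its value in $H$.

\begin{lem}\label{collapse}
The collapse is a system for $H*F$. Stripping rules of $\cS$ for $C$ at $p$ are stripping rules of the collapse for $y_p^{-1}Cy_p$.
\end{lem}
\begin{proof}
A down jump acts inside one run. Either that run keeps its endpoints, or it vanishes and the number of runs falls. This gives (S2) and (P1).

Down jumps at disjoint hits commute. Overlapping hits lie in one run, where both choices lead to the same avoider. By Newman's lemma, each element of the monoid $U$ presented by the rules has exactly one avoider. In $U$, paths of $\cS$ with the same endpoints and value are equal. So we can map $H*F$ to $U$ by sending $h\in H$ to a loop at $o$ of value $h$, and $y_p^{\pm1}$ to paths of value $1$ between $o$ and $p$. This map is inverse to the value map, which proves (S3).

For (P2), let $w$ and $w'$ be stripped, with $w'=[c]w$ in $U$ for a loop $[c]$ at $p$ of value $c\in C$. Write $w=\rho w_1$, where $\rho$ is the first run if that run begins at $p$, and is the empty path at $p$ otherwise. Let $\rho'$ be the avoider of $\cS$ obtained from $[c]\rho$. If $\rho$ is nonempty then so is $\rho'$, because a nonempty stripped loop has value outside $C$. Hence $\rho'w_1$ is an avoider, and it equals $w'$. So $\rho'$ is stripped, and $\rho'=\rho$ by (P2) in $\cS$.
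\end{proof}

\begin{lem}\label{bigstrip}
If $\cS$ has stripping rules for $B$ at $o$, then the collapse has stripping rules for $B*F$.
\end{lem}
\begin{proof}
For each site $p$, let $\pi_p$ be the stripped path from $o$ to $p$ with value in $B$. Note that $\pi_o$ is empty. Let $N$ bound the lengths of these paths and of all left sides of rules. For each nonempty path $u\colon p\to q$ of length at most $N$, take the following rules.
\begin{enumerate}
\item $\an u\to\an v$, whenever one down jump of $\cS$, of either kind, takes $\an\pi_pu$ to $\an v$.
\item $\an u\to\an$, if $\pi_pu=\pi_q$.
\end{enumerate}
These preserve cosets of $B*F$ and do not raise the number of runs.

For (P1), we may assume that the number of runs is constant, and consider only the first run $\rho$. If $\rho$ begins at $p$, associate to it the anchored word $\an\pi_p\rho$ of $\cS$. A rule of the second type fixes this anchored word and shortens $\rho$. Every other step performs a down jump on it. So (P1) follows from (P1) in $\cS$.

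For (P2), call a path \emph{idle} if its value in $H$ lies in $B$. Idle paths generate $B*F$ as a monoid. Given an avoider of the collapse, find its first run $\rho$ that is not idle. Record the coset $B\bar\rho$, the final site of $\rho$, and all later runs. If every run is idle, record nothing. Multiplying on the left by an idle path and reducing does not change the record. So the record depends only on the coset of $B*F$.

Now let $w$ be a nonempty stripped word of the collapse, whose first run $\rho$ begins at $p$. By the first type of rule, $\pi_p\rho$ is stripped in $\cS$. By the second type, $\pi_p$ is its longest prefix of the form $\pi_q$. In particular, $\rho$ is not idle. The record of $w$ therefore determines $\pi_p\rho$, hence $\rho$, and hence $w$.
\end{proof}

\begin{thm}\label{remove}
Suppose that $C_-$ is strippable in $H$. Suppose also that $C_+$ is a nontrivial proper free factor of a finitely generated free subgroup $K$ which is strippable in $H$. Then $G$ has a system with one site.
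\end{thm}
\begin{proof}
By Lemmas \ref{free}, \ref{head} and \ref{join}, there is a single system $\cS$ for $H$ with stripping rules for $C_-$ at a site $o$, and for \emph{every} finitely generated subgroup of $K$ at a site $\kappa$. Fix $\cS$, and let $y_1,\dots,y_m$ be the generators of the free group $F$ in its collapse.

Choose $1\ne a\in C_+$, and let $z$ be a basis element of a complementary free factor of $K$. The subgroups $z^lC_+z^{-l}$ generate their free product. So the elements $f_l=z^laz^{-l}$, for $1\le l\le m$, freely generate a group $F'$ with $\gen{C_+,F'}=C_+*F'\le K$. Introducing redundant generators gives
\[
G=\gen{\,H*F,\ t\mid t^{-1}ct=\varphi(c)\ \ (c\in C_+),\quad t^{-1}f_lt=y_l\ \ (1\le l\le m)\,},
\]
where $\varphi\colon C_+\to C_-$ is the original isomorphism. Thus $G$ is an HNN extension of $H*F$ with edge groups $C_+*F'$ and $C_-*F$. Taking $y_\kappa^{-1}t$ as the stable letter replaces the first of these by $y_\kappa^{-1}(C_+*F')y_\kappa$.

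By Lemmas \ref{collapse} and \ref{bigstrip}, the collapse of $\cS$ is a one-site system for $H*F$ with stripping rules for both edge groups. Proposition \ref{left} extends it to a one-site system for $G$.
\end{proof}

\section{Conclusion and Future Work}\label{secend}

Two ideas carried the proof. The first was to give each subgroup a normal form of its own, on sites of its own, so that no single normal form had to suit two Magnus subgroups. The second was to pay for those sites only once, at the top of the hierarchy. Several questions remain.
\begin{enumerate}
\item Does every finitely generated one-relator monoid have a finite complete rewriting system? This would solve their word problem. Our argument depends on Britton's lemma and does not apply to them.
\item Does every group with a system have a system with one site? By Lemma \ref{collapse}, it would be enough to know that finite complete rewriting systems pass to free factors. A positive answer would show that they pass to subgroups of finite index, a question studied in \cite{PW}.
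\item How small can a system for $\gen{X\mid r}$ be, in terms of $|X|$ and the length of $r$? We have made no attempt to economize.
\item Theorem \ref{mixed} asks only for suitable free subgroups of the base. For which other hierarchies of groups can these be supplied inductively?
\end{enumerate}

\end{document}
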